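\documentclass[a4paper,11pt]{article}
\usepackage[top=3cm,bottom=3cm,left=2.3cm,right=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,bbm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\1}{\mathbbm{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
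\newcommand{\fn}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Well-posedness by vanishing viscosity for a supercritical singular SPDE,
and its non-Gaussian fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the generalized surface quasi-geostrophic equation on
$\mathbb{T}^2$ or $\mathbb{R}^2$, with velocity
$\nabla^\perp(-\Delta)^{-1+\e}\vartheta$, in equilibrium with the Gibbs measure
of its energy. We add a dissipation and the matching noise. The dissipation may
be scaling supercritical, or zero. For small $\e>0$ we prove that all Galerkin
approximations with enough viscosity at the cutoff scale converge to a single
Markov process. This process solves the equation and depends continuously on
the dissipation. In the inviscid case on the plane it is self-similar with
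dynamical exponent $2+\e$, it is not Gaussian, and it remains random given its
initial value. This constructs a non-Gaussian renormalization group fixed point
of the kind predicted by Forster, Nelson and Stephen, and proves its
universality. We use no exact transformation and no comparison principle.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\X\in\{\mathbb{T}^2,\mathbb{R}^2\}$, $\Lambda=(-\Delta)^{1/2}$ and
$\alpha=1-\e$. The subject of this paper is the singular SPDE
\begin{equation}\label{SPDE}
 \partial_t u=-\sigma(\Lambda)u+B(u)+\sqrt{2\sigma(\Lambda)}\,\dot W,\qquad
 B(u)=-\Lambda^{-\alpha}\big(\nabla^\perp\Lambda^{-\alpha}u\cdot\nabla\Lambda^{\alpha}u\big),
\end{equation}
where $\dot W$ is a space-time white noise and $\sigma\ge0$. For $\sigma=0$ the
scalar $\vartheta=\Lambda^\alpha u$ solves the generalized surface
quasi-geostrophic (SQG) equation
$\partial_t\vartheta+\nabla^\perp\Lambda^{-2\alpha}\vartheta\cdot\nabla\vartheta=0$,
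which is the Euler equation for $\e=0$ and the SQG equation for $\e=1/2$. Its
energy is $\frac12\|u\|_{L^2}^2$. The Gibbs measure is therefore the law $\mu$
of spatial white noise, and it is formally invariant for every $\sigma$.

We set
\[ r=1+\e,\qquad z=2+\e . \]
The rescaling
\begin{equation}\label{scaling}
 u_\lambda(t,x)=\lambda u(\lambda^zt,\lambda x)
\end{equation}
preserves white noise and the nonlinearity, and it replaces $\sigma$ by
$\lambda^z\sigma(\cdot/\lambda)$. For $\sigma(\rho)=\nu\rho^{2\theta}$ the
equation is thus subcritical if $2\theta>z$, critical if $2\theta=z$, and
\emph{supercritical} if $2\theta<z$. In the last case the linear equation says
nothing about the small scales of $u$.

For equations with this structure, the energy solutions of \cite{GJ14,GJ13}
exist in part of the supercritical regime. Their uniqueness is known in
subcritical and critical cases \cite{GP20,GPP24}. Gr\"afner and Perkowski
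\cite{GP24} proved uniqueness for supercritical SDEs in finite dimensions, and
raised the problem of well-posedness for supercritical singular SPDEs. Convex
integration produces many solutions of such equations \cite{HZZ22}, but does
not single one out. For the scalar Burgers equation in one dimension, the
inviscid limit is the slope of the KPZ fixed point \cite{MQR21}. It was recently
constructed in \cite{GGP26} by a comparison of viscosities, which rests on the
Cole--Hopf transform and on monotonicity. No such structure is known
for~\eqref{SPDE}.

Solving a supercritical equation means finding a new object that describes its
small scales. Forster, Nelson and Stephen \cite{FNS77} predicted such an object
for a fluid in equilibrium just below dimension two: a non-Gaussian fixed point
of the renormalization group, with an exact dynamical exponent. In
\eqref{SPDE} the exponent $\e$ plays the role of the dimension deficit, much as
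in rigorous $\e$-expansions for Gibbs measures \cite{BMS03}. At the critical
dimension there is a detailed theory, see for instance
\cite{CK21,CGT23,CMT25,CKM26,Mou26}, and the limits identified there are
Gaussian. Fixed points are also the proposed explanation of spontaneous
stochasticity, that is, of inviscid limits which are random and independent of
the regularization. This has been developed for discrete multiscale systems and
shell models \cite{MR22,Mai25}.

We now give our results. Let $\mathfrak S$ be the set of functions
$\sigma:(0,\infty)\to[0,\infty)$ such that
\[ \sigma(\rho)/\rho\ \text{ is nondecreasing},\qquad
   \sigma(\rho)/\rho^{2r}\ \text{ is nonincreasing}. \]
It contains $0$ and all sums of terms $\nu\rho^{2\theta}$ with $\nu\ge0$ and
$\theta\in[\frac12,r]$, so it meets all three regimes. We write
$\sigma_j\to\sigma$ if $\sigma_j(\rho)/\rho\to\sigma(\rho)/\rho$ uniformly on
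bounded sets. Let $\Pi_N=\1_{\Lambda\le N}$ and $B_N(u)=\Pi_NB(\Pi_Nu)$. We
denote by $u^{N,\sigma}$ the stationary solution, with marginal $\mu$, of
\begin{equation}\label{approx}
 \partial_t u=-\sigma(\Lambda)u+B_N(u)+\sqrt{2\sigma(\Lambda)}\,\dot W ,
\end{equation}
see Lemma~\ref{lem:finiteN}. We call $(N,\sigma)$ \emph{resolved} if
$\sigma\in\mathfrak S$ and
\begin{equation}\label{resolved}
 \sigma(N)\ge\e^{-1/2}N^z .
\end{equation}
This is a scale-invariant bound on the Reynolds number at the cutoff. Every
$\sigma\in\mathfrak S$ is approximated by resolved pairs, for example by
$(N,\sigma+\e^{-1/2}N^{-\e}\rho^{2r})$.

\begin{theorem}\label{thm:main}
There is $\e_0>0$ such that the following holds for $\e\in(0,\e_0)$. For every
$\sigma\in\mathfrak S$ there is a continuous stationary Markov process
$u^\sigma$, with values in the tempered distributions on $\X$ and marginal
$\mu$, with these properties.
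\begin{enumerate}[i.]
\item For every sequence of resolved pairs with $N_j\to\infty$ and
$\sigma_j\to\sigma$, the processes $u^{N_j,\sigma_j}$ converge in law to
$u^\sigma$. Their semigroups converge strongly in $L^2(\mu)$.
\item The process $u=u^\sigma$ solves \eqref{SPDE}. For each Schwartz function
$\varphi$ and each $t$, the limit
$\mathcal B_t(\varphi)=\lim_{R\to\infty}\int_0^tB_R(u_s)(\varphi)\dd s$ exists
in $L^2$, and
\[ u_t(\varphi)-u_0(\varphi)+\int_0^tu_s(\sigma(\Lambda)\varphi)\dd s-\mathcal B_t(\varphi) \]
is a Brownian motion in the filtration of $u$, with variance
$2t\|\sigma(\Lambda)^{1/2}\varphi\|_{L^2}^2$.
\item If $\sigma_j\to\sigma$ in $\mathfrak S$, then $u^{\sigma_j}\to u^\sigma$
in law.
\end{enumerate}
\end{theorem}

For a subcritical power $\sigma$, the pair $(N,\sigma)$ is resolved when $N$ is
large, so $u^\sigma$ is the usual Galerkin limit. The theorem says that the
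solution map extends continuously across the critical threshold, all the way to
$\sigma=0$. The process $u^0$ is the fixed point.

\begin{theorem}\label{thm:fixed}
Let $\e\in(0,\e_0)$.
\begin{enumerate}[i.]
\item The process $u^0$ is not Gaussian.
\item Although $u^0$ solves the deterministic equation $\partial_tu=B(u)$, there
is no $t>0$ for which $u^0_t$ is a measurable function of $u^0_0$.
\item On $\mathbb{R}^2$ the law of $u^0$ is invariant under \eqref{scaling} for
all $\lambda>0$.
\item On $\mathbb{R}^2$, let $\sigma(\rho)=\nu\rho^{2\theta}$. If
$\theta\in[\frac12,\frac z2)$, then $(u^\sigma)_\lambda\to u^0$ in law as
$\lambda\to0$. If $\theta\in(\frac z2,r]$ and $\nu\ge\e^{-1/2}$, then
$(u^{1,\sigma})_\lambda\to u^0$ in law as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

Thus $u^0$ is both the small-scale limit of the supercritical equations and the
large-scale limit of a family of microscopic models at fixed coupling.

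\begin{remark}\leavevmode
\begin{enumerate}[i.]
\item The convergence is quantitative. For $\sigma=\nu\rho^{2r}$ and $\nu\to0$,
Theorem~\ref{thm:stability} gives the rate $\nu^{1/10}$ for the resolvents, in a
weighted norm.
\item All approximations have the same law at time $0$. Hence the convergence
in law extends to every initial law that is absolutely continuous with respect
to $\mu$.
\item Our uniqueness statement concerns limits of resolved approximations. We
do not claim that the equation, with or without an energy estimate, has only one
solution. The method needs $\e$ to be small and does not reach $\e=1/2$.
\end{enumerate}
\end{remark}

The proof takes place at the level of the resolvent equation. For each scale
$L$ we replace the modes above $L$ by an eddy viscosity $\gamma_L$. Any explicit
formula for $\gamma_L$ leaves an error which is small with $\e$ but does not
decay with the scale, and such an error rules out a proof of convergence. We
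therefore use the \emph{exact} correctors of \eqref{approx}, attached to an
arbitrary function of the low modes, as oscillating test functions in the manner
of Murat and Tartar \cite{MT97}. The result is an identity,
Proposition~\ref{prop:effective}. Its remainder is a small bilinear form in the
corrector and the solution, and it does not contain the dissipation above $L$.
The correctors satisfy these identities too. So we have a closed system from
which the regularization has disappeared, and the difference of two
regularizations can be estimated by a contraction argument.

\paragraph*{Relation with \cite{ABK26} and \cite{GGP26}.}
Armstrong, Bou-Rabee and Kuusi \cite{ABK26} treat a diffusion in a slightly
supercritical random incompressible drift. They obtain the exact exponent by an
induction over scales, in which a stable equation for the effective diffusivity
keeps errors from accumulating. Our a priori bound uses the same principle, and
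our equation \eqref{ODE} is the one-loop flow of \cite{FNS77}. The errors in
\cite{ABK26} do not improve with the scale, and uniqueness of the vanishing
diffusivity limit is left there as a question. Theorem~\ref{thm:main} answers
the analogous question for a nonlinear SPDE. As in \cite{GGP26}, we compare two
dissipations, but smallness of $\e$ takes the place of monotonicity. The Fock
space form of the generator follows \cite{GP20}. Approximating the resolvent by a
multiplier on Fock space goes back to \cite{LQSY04} and is central to
\cite{CGT23,CMT25}.

\paragraph{Plan of the paper.}
Section~\ref{sec:effective} derives the effective equations and the uniform
bounds. Section~\ref{sec:unique} compares two regularizations and proves the
two theorems. The appendix contains three auxiliary lemmas.

\paragraph{Notation.}
We take $\mathbb{T}^2=(\mathbb{R}/2\pi\mathbb{Z})^2$, and fields on a torus have
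mean zero. In the proofs $\X$ may also be a larger square torus. On a torus,
$\int\dd k$ is the Riemann sum over the nonzero points of the dual lattice.
Constants in $\lesssim$, $\simeq$ and $O(\cdot)$ are absolute unless a subscript
says otherwise. In particular they do not depend on $\e,N,\sigma$ or $\X$. We
always assume that $\e$ is small, and we set
\[ \delta=\e^{1/3},\qquad K=e^{\delta/\e},\qquad \LL=\{1,K,K^2,\dots\},\qquad
   g^2=\frac{4\e}{\pi\alpha^2}. \]
Thus $K^\e=e^\delta$ is close to $1$, while $1/\log K=\delta^2$ is small. From
now on we change time by the factor $2\pi g\ge\sqrt\e$ and rename $2\pi g\sigma$
as $\sigma$. The nonlinearity becomes $2\pi gB$, and ``resolved'' will mean
$\sigma(N)\ge N^z$, which follows from \eqref{resolved}.

\section{Construction of effective equations}\label{sec:effective}

Throughout this section $(N,\sigma)$ is resolved.

\subsection{The generator on Fock space}

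A \emph{configuration} is a finite list $\zeta=(k_1,\dots,k_n)$ of momenta,
which we call particles. The chaos expansion identifies $L^2(\mu)$ with the
space $\cH$ of symmetric functions of $\zeta$ that are square integrable for
$\int\dd\zeta=\sum_n\frac1{n!}\int\dd k_1\cdots\dd k_n$. We write $\|\cdot\|$
for its norm, $\cH_{\ge i}$ for the functions supported in $\{n\ge i\}$, and
$\cH^N$ for those supported where all $|k_j|\le N$. We will often use
\begin{equation}\label{sumint}
 \int\sum_{\xi\subset\zeta}F(\xi,\zeta\setminus\xi)\dd\zeta=\iint F(\xi,\eta)\dd\xi\dd\eta .
\end{equation}
Let $\dG(\gamma)$ denote multiplication by $\sum_j\gamma(k_j)$, and set
\[ P=\sum_jk_j,\qquad M=\sum_j|k_j|,\qquad E=\sum_j|k_j|^{2r},\qquad \cS=\sum_j\sigma(|k_j|). \]

In Fourier variables the nonlinearity is
$\frac g2\int c(p,k-p)\hat u(p)\hat u(k-p)\dd p$, where
\[ c(p,q)=(p\times q)\frac{|q|^{2\alpha}-|p|^{2\alpha}}{(|p|\,|q|\,|p+q|)^\alpha}. \]
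Let $k=p+q$. The mean value theorem, the bound
$|p\times q|\le|k|(|p|\wedge|q|)$ and a Taylor expansion give
\begin{equation}\label{vertex}
 |c(p,q)|\le2|k|^r,\qquad
 c(p,q)^2=\alpha^2|k|^{2r}\big(\sin^22(\arg k-\arg q)+O(|k|/|q|)\big).
\end{equation}
Put $c_N=c\,\1_{|p|,|q|,|p+q|\le N}$. For a symmetric function $h(p,q)$ define
$\cA_+[h]$ by
\[ \langle\cA_+[h]f,v\rangle=\frac g2\iiint h(p,q)c_N(p,q)f(\zeta,p+q)v(\zeta,p,q)\dd p\dd q\dd\zeta , \]
and let $\cA_+=\cA_+[1]$. The generator of \eqref{approx} is
\[ \cL=-\cS+\cA,\qquad \cA=\cA_+-\cA_+^* . \]
Indeed, let $a_kv=v(\cdot,k)$. Multiplication by $\hat u(k)$ is $a_k^*+a_{-k}$,
so the nonlinearity contributes
$\frac g2\iint c_N(p,q)(a_p^*+a_{-p})(a_q^*+a_{-q})a_{p+q}$. We have
$c_N(p,q)+c_N(q,l)+c_N(l,p)=0$ whenever $p+q+l=0$. Hence the term with three
annihilators vanishes, and the two mixed terms add up to $-\cA_+^*$.

All these operators have real kernels, so we work with real functions on
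configurations. They preserve $\cH^N$ and commute with functions of $P$.
Conjugation by $(-1)^n$ changes the sign of $\cA$.

For $L\ge1$ and $\beta\in\{0,\e/10\}$ we define
\[ w_L(M)=L^{-\e}\Big(1\wedge\frac LM\Big)^{3\e/2},\qquad
 |v|_L^2=\int\big(E+L^\e(1+\cS)\big)w_L\,v^2\dd\zeta,\qquad
 \tn{v}_\beta=\sup_{L\in\LL}L^{-\beta}|v|_L . \]
The factor $L^{-\e}$ is the expected eddy viscosity at scale $L$. Changing $L$
by a factor of at most $2K$ changes $w_L$ and $|v|_L$ by bounded factors. We
also note that
\begin{equation}\label{gain}
 w_L=(L/J)^{\e/2}w_J\quad\text{on }\{M\ge J\},\qquad L\le J .
\end{equation}
For a one-particle function $\psi$ let $\|\psi\|_E=\|E^{1/2}\psi\|$. Let
$R\ge1$. Since $\e\int_{|p|+|k-p|\ge R}(|p|+|k-p|)^{-2-3\e/10}\dd p\lesssim R^{-3\e/10}$,
we get from \eqref{vertex} that
\begin{equation}\label{source}
 \big\|(Ew_R)^{-1/2}\cA_+[h]\psi\big\|\lesssim R^{-\e/2}\|\psi\|_E
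 \qquad\text{if }|h|\le(M/R)^{\e/10}\1_{M\ge R}.
\end{equation}

The next lemma gives the bounds on the nonlinearity that we need. In it we write
$k=p+q$, $m=|p|\wedge|q|$, $M_1=M(\zeta)+|k|$ and $M_2=M(\zeta)+|p|+|q|$. The
variable $\zeta$ may also be a pair of configurations.

\begin{lemma}[Trilinear bound]\label{lem:schur}
Let $\omega\ge1$ and let $F_1(\zeta,k)$, $F_2(\zeta,p,q)$, $h(\zeta,p,q)$ be
nonnegative. Then
\[ g\iiint|c|\,hF_1F_2\lesssim I_2^{1/2}\Big(\iint F_1^2\,\Theta\dd k\dd\zeta\Big)^{1/2},\qquad
 I_2=\iiint F_2^2\,\frac{|p||q|^{2r}+|q||p|^{2r}}{M_2}\,w_\omega(M_2), \]
in each of the following cases:
\begin{enumerate}[i.]
\item $h\le\big(1\wedge\frac{\omega}{m\wedge|k|}\big)^{2/3}$ and
$\Theta=\omega^{1+\e}|k|+(|k|\wedge\omega)M_1/w_\omega(M_1)$;
\item $h\le\1_{M_1\le\omega}\min\{m/\omega,\,1,\,(K\omega/m)^{2/3}\}$ and
$\Theta=\delta|k|^{2r}\omega^{-\e}$;
\item $h\le\1_{M_1\ge\omega}(1\wedge K^2M_1/m)^{2/3}$ and
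$\Theta=\delta|k|M_1/w_\omega(M_1)$.
\end{enumerate}
If $F_2=|v|$, then $I_2\le2\int Ew_\omega v^2$.
\end{lemma}

\begin{proof}
The last claim follows from \eqref{sumint}. For the others, apply the
Cauchy--Schwarz inequality and \eqref{vertex}. By symmetry we may assume
$m=|p|$. Then $|q|\ge(|p|+|k|)/3$ and $M_2\le M_1+2|p|$. So the bound holds with
$\Theta$ replaced by
\[ \e|k|^{2r}\frac{M_1}{w_\omega(M_1)}\int_{|p|\le M_1}\frac{h^2\dd p}{|p|(|p|+|k|)^{2r}}
 +\e|k|^{2r}\int_{|p|>M_1}\frac{h^2\dd p}{|p|^{2r}w_\omega(|p|)} . \]
In case i.\ the first integral is $\lesssim|k|^{-2r}(|k|\wedge\omega)$. The
second term is
\[ \lesssim|k|^{2r}(1\wedge\omega/|k|)^{4/3}\omega^\e(|k|\wedge\omega)^{-2\e}\le\omega^{1+\e}|k|. \]
In case ii.\ both terms are $\lesssim\e\log K\,|k|^{2r}\omega^{-\e}$. In case
iii.\ the first integral is $\lesssim|k|^{1-2r}$ and the second is
$\lesssim\log K\,M_1^{-2\e}/w_\omega(M_1)$. We conclude with $\e\log K=\delta$
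and $|k|\le M_1$.
\end{proof}

\subsection{Correctors and the effective equation}

By Lemma~\ref{lem:finiteN}, for $i\in\{1,2\}$ and $f\in\cH^N_{\ge i}$ there is a
unique $v\in\cH^N_{\ge i}$ with
\begin{equation}\label{resolvent}
 (1+\cS-\cA)v=f\quad\text{on }\{n\ge i\},
\end{equation}
and $\tn{v}_0<\infty$. For $i=1$ this is $v=(1-\cL)^{-1}f$.

For $\omega\ge1$ set
\[ \phi_\omega(k)=\big(1-(\omega/|k|)^{2/3}\big)_+,\qquad
   \Phi_\omega(\zeta)=\prod_j\phi_\omega(k_j). \]
The factor $\Phi_\omega$ removes every configuration with a particle below
$\omega$, and it suppresses those with too many particles. For $L\in\LL$ we
will average over $\omega\in[L,KL]$ with the probability measure
$\dd\omega/(\omega\log K)$. Let $\bar\Phi_L$ be the average of $\Phi_\omega$. On
pairs it satisfies
\begin{equation}\label{Phibar}
 \bar\Phi_L(p,q)=0\ \text{ if }m\le L,\qquad 0\le1-\bar\Phi_L(p,q)\le2(1\wedge KL/m)^{2/3}.
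\end{equation}

\begin{definition}[Corrector and eddy viscosity]
For $L\in\LL$, let $\chi_L$ be the solution of \eqref{resolvent} with $i=2$ and
$f=\cA_+[\1_{m>L}]\1_{|k|\le L}$. For $|k|\le L$ let
\[ \gamma_L(k)=\frac g2\int(\bar\Phi_Lc_N\chi_L)(p,k-p)\dd p . \]
A one-particle function $\psi$ is \emph{$L$-normalized} if it is supported in
$\{|k|\le L\}$ and $\|\psi\|_E\le L^{\e/2}$. We set
$[\chi]_L=\sup_\psi|\psi(P)\chi|_L$, where the supremum is over $L$-normalized
$\psi$.
\end{definition}

Momentum is conserved, so $\psi(P)\chi_L$ solves \eqref{resolvent} with $i=2$ and
$f=\cA_+[\1_{m>L}]\psi$. Moreover,
\begin{equation}\label{gammaform}
 \int\gamma_L\psi^2\dd k=\langle\cA_+[\bar\Phi_L]\psi,\psi(P)\chi_L\rangle .
\end{equation}

Let $G$ be supported in $\{M\le L\}$. The effective form at scale $L$ is
\[ Q_L(G,v)=\big\langle\big(1+\cS+\dG(\gamma_L)\big)G,v\big\rangle
 +\big\langle\big(\cA-\cA_+[\bar\Phi_L]\big)G,v\big\rangle . \]
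Its integrals converge absolutely by Lemma~\ref{lem:schur}.i. Given
$\chi\in\cH_{\ge2}$, we attach $\chi$ to one particle of $G$ by setting
\[ U(\xi;\eta)=G(\xi,P(\eta))\,(-1)^{n(\eta)}\chi(\eta),\qquad
 T_\omega(\zeta)=\sum_{\xi\subset\zeta}\Phi_\omega(\zeta\setminus\xi)\,U(\xi;\zeta\setminus\xi). \]
With $k=p+q$ and $\Delta_\omega=\phi_\omega(k)-\phi_\omega(p)\phi_\omega(q)$ we
also define
\begin{equation}\label{remainder}
\begin{aligned}
 \cR_\omega=\iint_{\eta\ne\emptyset}&\Phi_\omega(\eta)\Big\{\cS(\xi)U(\xi;\eta)v(\xi,\eta)\\
 &+\frac g2\iint c_N\big[U(\xi,k;\eta)+\Delta_\omega U(\xi;\eta,k)\big]v(\xi,\eta,p,q)\dd p\dd q\\
 &-\frac g2\iint c_N\big[U(\xi,p,q;\eta)+2\phi_\omega(q)U(\xi,p;\eta,q)\\
 &\hspace{38mm}-\Delta_\omega U(\xi;\eta,p,q)\big]v(\xi,\eta,k)\dd p\dd q\Big\}\dd\xi\dd\eta .
\end{aligned}
\end{equation}
Let $\bar T_L(G,\chi)$ and $\bar\cR_L(G,\chi,v)$ be the averages over $\omega$.
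They are linear in each argument.

\begin{lemma}[Decoupling]\label{lem:decoupling}
For every $\chi\in\cH_{\ge2}$ and every $v$,
\[ |\bar\cR_L(G,\chi,v)|\lesssim\delta\,[\chi]_L|G|_L|v|_L,\qquad
   \|\bar T_L(G,\chi)\|\lesssim[\chi]_L|G|_L . \]
The first bound holds with absolute values inside all integrals.
\end{lemma}

\begin{proof}
We show that $\cR_\omega$ is localized where $M$ is of order $\omega$. The factor
$\delta$ then comes from the average. Write $x=M/\omega$ and
\[ W_\omega=\1_{x>1}x^{-1/10}(EM^{-\e}+\cS). \]
We have $W_\omega\lesssim(E+L^\e\cS)w_L$. Since
$\int_L^{KL}\1_{x>1}x^{-1/10}\dd\omega/\omega\lesssim(1\wedge KL/M)^{1/10}$, the
average of $W_\omega$ is $\lesssim\delta^2(E+L^\e\cS)w_L$.

Norms of $U$ are taken in the variable $\eta$ and then in $L^2(\dd\xi)$. By the
definition of $[\chi]_L$ and \eqref{sumint},
\[ |U|_L^2\le[\chi]_L^2L^{-\e}\int\|G(\xi,\cdot)\|_E^2\dd\xi\le[\chi]_L^2|G|_L^2 . \]
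For the first claim it therefore suffices to prove
\begin{equation}\label{localized}
 |\cR_\omega|\lesssim\|W_\omega^{1/2}U\|\,|v|_L+|U|_L\,\|W_\omega^{1/2}v\| .
\end{equation}

In \eqref{remainder} we have $M(\xi)\le L\le\omega$, while $\eta$ is nonempty
and all its particles exceed $\omega$. This has two consequences. First, $\xi$
and $\eta$ are determined by their union. So integrals of $v^2$ over $(\xi,\eta)$
are bounded by integrals over one configuration. Second, wherever
$U(\xi';\eta')$ occurs, $M(\xi')\le\omega$ and $\eta'$ has a particle above
$\omega$. So the values of $M$, $E$ and $\cS$ on $(\xi',\eta')$ are at most twice
their values on $\eta'$.

Since $\sigma(\rho)/\rho$ is nondecreasing,
$\cS(\xi)\le\sigma(\omega)\le\omega\cS(\eta)/M(\eta)$. Hence the first term of
\eqref{remainder} is $\lesssim\|W_\omega^{1/2}U\|\,\|W_\omega^{1/2}v\|$.

Lemma~\ref{lem:schur}.i.\ applies to each of the other five terms. In three of
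them one of $p,q,k$ is an argument of $G$, so $m\wedge|k|\le\omega$. In the other
two, $|\Delta_\omega|\le3(1\wedge\omega/(m\wedge|k|))^{2/3}$. We take as $F_2$
the factor containing $p,q$. We take as $F_1$ the factor containing $k$,
multiplied by $\Phi_\omega(\eta)$. Then $I_2^{1/2}$ is $\lesssim|v|_L$ or
$\lesssim|U|_L$. By \eqref{sumint}, it remains to show that for a fixed
configuration $(\xi,\eta,k)$
\begin{equation}\label{count}
 \sum\Phi_\omega(\eta)^2\,\Theta\lesssim W_\omega ,
\end{equation}
where the sum is over the possible choices of the marked particle $k$.

Let $l\ge1$ be the number of particles above $\omega$ in this configuration. The
other particles contribute at most $2\omega$ to $M$. Thus
$\sum(|k|\wedge\omega)\le3l\omega$, and H\"older's inequality gives
$M^{2r}\lesssim l^{2r-1}E$. Therefore
\[ \sum\Theta\lesssim\omega^{1+\e}M+l\omega M^{1+\e}x^{\e/2}
 \lesssim l\,x^{-1+\e/2}M^z\lesssim l^{2r}x^{-1+\e/2}EM^{-\e}. \]
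The configuration $\eta$ has at least $l/2$ particles, so Jensen's inequality
gives
\[ \Phi_\omega(\eta)\le\exp\Big(-\sum_{k'\in\eta}(\omega/|k'|)^{2/3}\Big)
 \le\exp\big(-(l/2)^{5/3}x^{-2/3}\big). \]
Hence $\Phi_\omega(\eta)^2l^{2r}\lesssim x^{4r/5}$. As
$\frac{4r}5-1+\frac\e2\le-\frac1{10}$, this proves \eqref{count} and
\eqref{localized}.

Finally, $Ew_L\ge1$ on nonempty configurations whose particles all exceed $L$.
So $\|T_\omega\|^2=\iint\Phi_\omega(\eta)^2U^2\le|U|_L^2$.
\end{proof}

\begin{proposition}[Effective equation]\label{prop:effective}
Let $v$ solve \eqref{resolvent}, let $L\in\LL$, and let $G\in\cH^N_{\ge i}$ be
supported in $\{M\le L\}$. Then
\begin{equation}\label{effective}
 Q_L(G,v)=\langle G-\bar T_L(G,\chi_L),f\rangle+\bar\cR_L(G,\chi_L,v).
\end{equation}
If $f$ is an $i$-particle function, the term with $\bar T_L$ vanishes.
\end{proposition}

\begin{proof}
We have $T_\omega\in\cH^N_{\ge i+1}$, which gives the last claim. We test
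\eqref{resolvent} with $T_\omega$, as Lemma~\ref{lem:finiteN} allows. Dropping the
index $\omega$ and writing $\eta=\zeta\setminus\xi$, we have
\begin{align*}
 T(\zeta,k)&=\sum_{\xi\subset\zeta}\Phi(\eta)\big[U(\xi,k;\eta)+\phi(k)U(\xi;\eta,k)\big],\\
 T(\zeta,p,q)&=\sum_{\xi\subset\zeta}\Phi(\eta)\big[U(\xi,p,q;\eta)+\phi(q)U(\xi,p;\eta,q)\\
 &\hspace{26mm}+\phi(p)U(\xi,q;\eta,p)+\phi(p)\phi(q)U(\xi;\eta,p,q)\big].
\end{align*}
Insert these in $\langle\cA_+T,v\rangle$ and $\langle T,\cA_+v\rangle$, and use
\eqref{sumint}.

For fixed $\xi$, the function $U(\xi;\cdot)$ solves the adjoint equation
\[ (1+\cS+\cA)U(\xi;\cdot)=\cA_+[\1_{m>L}]G(\xi,\cdot)\quad\text{on }\{n\ge2\}, \]
where $G(\xi,\cdot)$ is viewed as a one-particle function. Pair this equation
with $\Phi(\cdot)v(\xi,\cdot)$ and integrate in $\xi$. The right hand side
becomes $\langle\cA_+[\Phi]G,v\rangle$. We subtract the resulting identity from
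the expansion of $\langle(1+\cS+\cA)T,v\rangle$, one chaos at a time. The
remaining terms with $\eta\ne\emptyset$ form $\cR_\omega$. The only remaining term
with $\eta=\emptyset$ is
\[ -\frac g2\iiint c_N\,\phi(p)\phi(q)\,\chi_L(p,q)\,G(\xi,k)\,v(\xi,k)\dd p\dd q\dd\xi , \]
and its average over $\omega$ is $-\langle\dG(\gamma_L)G,v\rangle$. We obtain
\[ \langle\bar T_L,f\rangle=\langle\cA_+[\bar\Phi_L]G,v\rangle-\langle\dG(\gamma_L)G,v\rangle+\bar\cR_L . \]
Subtracting this from $\langle(1+\cS+\cA)G,v\rangle=\langle G,f\rangle$ gives
\eqref{effective}.
\end{proof}

\subsection{A priori bounds}

Let $s(\rho)=\sigma(\rho)\rho^{-2r}$. We define a reference eddy viscosity $D$ by
$D=0$ on $[N,\infty)$ and
\begin{equation}\label{ODE}
 D(\rho)=\e\int_\rho^N\frac{t^{-2\e}}{b(t)}\frac{\dd t}t,\qquad b=s+D,\qquad\rho\le N .
\end{equation}
Then $(b^2-\rho^{-2\e})'=2bs'\le0$ and $b(N)\ge N^{-\e}$. Hence, for $\rho\le N$,
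\begin{equation}\label{ODEbounds}
 b(\rho)\ge\rho^{-\e},\qquad D(\rho)\le\rho^{-\e},\qquad|\rho D'(\rho)|\le\e\rho^{-\e}.
\end{equation}
Set $\gamma^0_L(k)=|k|^{2r}D(L)$. For a family $y=(y_L(k))_{L\in\LL,|k|\le L}$ let
\[ \fn{y}_\beta=\operatorname*{ess\,sup}_{L,k}L^{\e-\beta}|k|^{-2r}|y_L(k)|,\qquad
   \tilde y(p,q)=y_\ell(p)+y_\ell(q), \]
where $\ell$ is the smallest point of $\LL$ with $\ell\ge|p|+|q|$. We call
$\gamma$ \emph{admissible} if $\fn{\gamma-\gamma^0}_0\le d_0$, where
$d_0\le\frac12$ is the absolute constant of Lemma~\ref{lem:flow}. For
$|k|\le L\wedge N$ we have $s(|k|)+D(L)\ge L^{-\e}$. So admissibility implies
\begin{equation}\label{coercive}
 \sigma(|k|)+\gamma_L(k)\ge\tfrac14\big(\sigma(|k|)+L^{-\e}|k|^{2r}\big).
\end{equation}
On pairs we put
\[ \Sigma=1+\cS+\tilde\gamma,\qquad
   \cI[F]_L(k)=\frac{g^2}2\int(\bar\Phi_Lc_N^2F)(p,k-p)\dd p . \]
By \eqref{coercive}, $\Sigma\gtrsim M^z$ when $|p|,|q|\le N$.

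\begin{lemma}[Energy estimate]\label{lem:energy}
Let $\gamma$ be admissible and $\kappa_L=(1-M/L)_+$. If $\kappa_Lv\in\cH^N$, then
\[ |\1_{M\le L/2}v|_L^2\le8Q_L(\kappa_Lv,v)+O(\sqrt\delta)|v|_L^2 . \]
Moreover, $\tn{v}_\beta\lesssim\sup_{L\in\LL}L^{-\beta}|\1_{M\le L/2}v|_L$ for
every $v$.
\end{lemma}

\begin{proof}
By \eqref{coercive}, the first term of $Q_L(\kappa_Lv,v)$ is at least
$\frac18|\1_{M\le L/2}v|_L^2$. The second term equals
\[ \frac g2\iiint c_N\big[\kappa_L(M_1)(1-\bar\Phi_L(p,q))-\kappa_L(M_2)\big]v(\zeta,k)v(\zeta,p,q). \]
The bracket vanishes if $M_1>L$. If $m\le L$, its modulus is at most $2m/L$,
because $0\le M_2-M_1\le2m$. If $m>L$, then $\kappa_L(M_2)=0$ and we use
\eqref{Phibar}. So Lemma~\ref{lem:schur}.ii.\ bounds this term by
$O(\sqrt\delta)|v|_L^2$.

Comparing the weights on each configuration gives
\[ |v|_L^2\lesssim\delta\sum_{L'\in\LL,\,L'\ge L}(L/L')^{\e/2}|\1_{M\le L'/2}v|_{L'}^2 . \]
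The last claim follows, since $2\beta\le\e/5$.
\end{proof}

\begin{lemma}[Two-particle estimate]\label{lem:pairs}
Let $\gamma$ be admissible and $L_0\in\LL$. Let $H\in\cH^N$ be a two-particle
function supported in $\{M>L_0\}$. Set $|H|_*=\|(Ew_{L_0})^{-1/2}H\|$ and
$G_L=\1_{L/K<M\le L}H/\Sigma$. Then, for $v\in\cH_{\ge2}$,
\[ \Big|\langle H,v\rangle-\sum_{L\in\LL}Q_L(G_L,v)\Big|\lesssim\sqrt\delta\,|H|_*|v|_{L_0},\qquad
 \sum_{L\in\LL}(L/L_0)^{\e/10}|G_L|_L\lesssim\delta^{-1/2}|H|_* . \]
\end{lemma}

\begin{proof}
Since $v$ has no one-particle component, the difference on the left is
$-\sum_L\langle\cA_+[1-\bar\Phi_L]G_L,v\rangle$. We apply
Lemma~\ref{lem:schur}.iii.\ with $\omega=L_0$ and $F_1=|H|/\Sigma$, using
\eqref{Phibar} and $L<KM_1$. The first bound follows because
$M^2/\Sigma^2\lesssim1/E$.

Next, \eqref{coercive} gives
$|G_L|_L^2\lesssim\int\Sigma G_L^2\lesssim(L_0/L)^{\e/2}|\1_{L/K<M\le L}H|_*^2$.
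The second bound follows from the Cauchy--Schwarz inequality and
$\sum_{L\ge L_0}(L_0/L)^{3\e/10}\lesssim1/\delta$.
\end{proof}

\begin{proposition}\label{prop:apriori}
The family $\gamma$ is admissible. Let $L_0\in\LL$, let $\psi$ be
$L_0$-normalized, and set $v=\psi(P)\chi_{L_0}$ and $f=\cA_+[\1_{m>L_0}]\psi$.
Then $\tn{v}_0\lesssim1$, and for $H$ as in Lemma~\ref{lem:pairs}
\begin{equation}\label{pairs}
 |\langle H,v-f/\Sigma\rangle|\lesssim\sqrt\delta\,|H|_* .
\end{equation}
\end{proposition}

\begin{proof}
Let $A$ be the supremum of $\tn{v}_0$ over $L_0$ and $\psi$, so that
$[\chi_L]_L\le A$ for all $L$. Assume first that $\gamma$ is admissible and
$A\le\delta^{-1/2}$. Take $G=\kappa_Lv$ in \eqref{effective}. By \eqref{source},
$|\langle G,f\rangle|\lesssim\tn{v}_0$. Lemmas~\ref{lem:decoupling} and
\ref{lem:energy} give
\[ \tn{v}_0^2\lesssim\tn{v}_0+\sqrt\delta\,\tn{v}_0^2 , \]
so $A\lesssim1$. Now \eqref{effective} reads
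$Q_L(G_L,v)=\langle G_L,f\rangle+O(\delta|G_L|_L)$, and Lemma~\ref{lem:pairs}
gives \eqref{pairs}.

Take $H=\cA_+[\bar\Phi_{L_0}]\psi$, for which $|H|_*\lesssim1$ by
\eqref{source}. By \eqref{gammaform}, and since $\psi$ is arbitrary, we get
$\fn{\gamma-\cI[1/\Sigma]}_0\lesssim\sqrt\delta$. Let $y=\gamma-\gamma^0$ and
$\Sigma^0=1+\cS+\tilde\gamma^0$. Lemma~\ref{lem:flow}.i.\ yields
\[ \fn{y+\cI[\tilde y/(\Sigma\Sigma^0)]}_0\lesssim\sqrt\delta , \]
and Lemma~\ref{lem:flow}.ii.\ yields $\fn{y}_0\lesssim\sqrt\delta$. For small
$\e$ we have thus improved both assumptions by a factor $2$.

To remove the assumptions, replace $\sigma$ by $\sigma+t\rho^{2r}$ with $t\ge0$.
These pairs are resolved. Only the finitely many $\chi_L$ with $L<N$ are nonzero.
By the energy identity in Lemma~\ref{lem:finiteN} and by \eqref{gammaform}, the
numbers $A$ and $\fn{\gamma-\gamma^0}_0$ are finite, continuous in $t$, and tend
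to $0$ as $t\to\infty$. So the assumptions hold for all $t\ge0$.
\end{proof}

\begin{corollary}\label{cor:resolvent}
Let $f\in\cH^N_{\ge1}$ and $v=(1-\cL)^{-1}f$.
\begin{enumerate}[i.]
\item We have $\tn{v}_0\lesssim\|f\|$.
\item If $f$ is a one-particle function, then $fv\ge0$ and
$\tn{v}_0^2\lesssim\langle f,v\rangle$.
\item If $f=\cA_+[h]\psi$ for a one-particle $\psi$, with $|h|\le\1_{M\ge R}$ and
$R\ge0$, then $\langle f,v\rangle\lesssim(1+R)^{-\e}\|\psi\|_E^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
As above, $\tn{v}_0^2\lesssim\sup_L|\langle G-\bar T_L(G,\chi_L),f\rangle|$ with
$G=\kappa_Lv$. Together with Lemma~\ref{lem:decoupling} this gives i.

In ii., the resolvent is accretive and commutes with functions of $P$. So it
acts between one-particle functions as a nonnegative multiplier. Hence $fv\ge0$
and $0\le\langle G,f\rangle\le\langle v,f\rangle$.

In iii., \eqref{source} and the bound $\|\1_{M\le1}f\|\lesssim\|\psi\|_E$ give
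$|\langle F,f\rangle|\lesssim(1+R)^{-\e/2}\|\psi\|_E\tn{F}_0$ for all $F$. The
two-particle part of $\bar T_L$ is $\bar\Phi_LG^{(1)}(P)\chi_L$, where $G^{(1)}$
is the one-particle part of $G$. Its norm $\tn{\cdot}_0$ is $\lesssim|G|_L$ by
Proposition~\ref{prop:apriori}. So
$\tn{v}_0\lesssim(1+R)^{-\e/2}\|\psi\|_E$, and we take $F=v$.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

\subsection{Stability of the resolvent}

In this section $\beta=\e/10$. The following estimate asks nothing of the two
regularizations above the scale $J$, except that they are resolved.

\begin{theorem}[Stability]\label{thm:stability}
Let $(N,\sigma)$ and $(N',\sigma')$ be resolved, with generators $\cL$ and
$\cL'$. Let $2\le J\le N\wedge N'$ and assume that
\begin{equation}\label{close}
 |\sigma(\rho)-\sigma'(\rho)|\le J^{-\e}(\rho/J+\rho^{2r}),\qquad\rho\le J .
\end{equation}
Then, for $f$ supported in $\{M\le J\}$ and all $L\ge1$,
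\[ \big\|\1_{M\le L}\big((1-\cL)^{-1}f-(1-\cL')^{-1}f\big)\big\|\lesssim\delta^{-1/2}(L/J)^{\beta}\|f\| . \]
\end{theorem}

\begin{proof}
We may compare both pairs with $(N,\sigma\vee\sigma')$, so we assume
$\sigma\le\sigma'$. All norms are taken with $\sigma$. The bounds of
Section~\ref{sec:effective} then hold for the primed objects as well. Set
\[ y=\gamma-\gamma',\qquad d=\fn{y}_\beta,\qquad
   X=\sup_{L_0,\psi}\tn{\psi(P)(\chi_{L_0}-\chi'_{L_0})}_\beta , \]
where $\psi$ is $L_0$-normalized. Both numbers are finite by
Proposition~\ref{prop:apriori}, and $[\chi_L-\chi_L']_L\le L^\beta X$.

\emph{Step 1: The equation for the difference.}
We treat two cases together. In case (a), $v=\psi(P)\chi_{L_0}$ and
$v'=\psi(P)\chi'_{L_0}$ with an $L_0$-normalized $\psi$, and $i=2$. In case (b),
$v$ and $v'$ are the two resolvents of $f\in\cH_{\ge1}$ with $\|f\|=1$, and
$i=1$. In both cases $\tn{v}_0+\tn{v'}_0\lesssim1$, and the two sources agree on
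$\{M\le J\}$.

Let $L\in\LL$ with $L\le J/2$, and let $G\in\cH_{\ge i}$ be supported in
$\{M\le L\}$. In the primed equation \eqref{effective} we replace $\cS'$ by $\cS$
and $c_{N'}$ by $c_N$, keeping $\gamma_L'$ and $\chi_L'$. We claim that this
costs $O((L/J)^{\e/4}|G|_L)$.

The symbol $\cS'$ is only evaluated on $\{M\le L\}$, where
$\cS'-\cS\le(L/J)^\e L^{-\e}(1+E)$ by \eqref{close}. This settles its occurrence
in $Q_L'$. In \eqref{remainder} we use in addition that
$L^{-\e}(1+E(\xi))\le2L^z\le2(Ew_L)(\eta)$. The vertices $c_N$ and $c_{N'}$
differ only if $M_2>J$, and in $Q_L'$ this forces $m>L$. We repeat the
applications of Lemma~\ref{lem:schur} made in Lemmas~\ref{lem:decoupling} and
\ref{lem:energy}, with $I_2$ restricted to $\{M_2>J\}$. By \eqref{gain} and the
bounds on $\tn{\cdot}_0$, we gain $(L/J)^{\e/2}$ in $I_2$. This proves the claim.

Let $V=v-v'$. We subtract the two equations and write
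\[ \bar\cR_L(G,\chi_L,v)-\bar\cR_L(G,\chi'_L,v')
 =\bar\cR_L(G,\chi_L,V)+\bar\cR_L(G,\chi_L-\chi_L',v'). \]
In case (a), Lemma~\ref{lem:decoupling} gives
\begin{equation}\label{difference}
 Q_L(G,V)=-\langle\dG(y_L)G,v'\rangle
 +O\Big(L^\beta|G|_L\big(\delta\tn{V}_\beta+\delta X+J^{-\beta}\big)\Big).
\end{equation}
In case (b) there is the further term
$\langle\bar T_L(G,\chi_L'-\chi_L),f\rangle=O(L^\beta X|G|_L)$.

\emph{Step 2: The eddy viscosities control the solutions.}
The first term on the right of \eqref{difference} is $O(L^\beta d|G|_L)$. For
$L\le J/2$ we take $G=\kappa_LV$. For $L>J/2$ we simply use
$L^{-\beta}|V|_L\lesssim J^{-\beta}$. In case (a), Lemma~\ref{lem:energy} gives
\[ \tn{V}_\beta^2\lesssim\tn{V}_\beta\big(d+\sqrt\delta\,\tn{V}_\beta+\delta X+J^{-\beta}\big)+J^{-2\beta}. \]
Taking the supremum over $L_0$ and $\psi$, and then repeating the argument in
case (b), we find
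\begin{equation}\label{Xbound}
 X\lesssim d+J^{-\beta},\qquad\text{and in case (b)}\quad\tn{V}_\beta\lesssim d+J^{-\beta}.
\end{equation}

\emph{Step 3: The eddy viscosities are close.}
Consider case (a), with primed source $f'$. Let $R$ be the largest point of $\LL$
with $R\le J/2$, and let $H=\1_{M\le R}\cA_+[\bar\Phi_{L_0}]\psi$. By
\eqref{gammaform} and \eqref{source},
\[ \int y_{L_0}\psi^2\dd k=\langle H,V\rangle+O(L_0^\beta J^{-\beta}). \]
Lemma~\ref{lem:pairs} and \eqref{difference} give
\[ \langle H,V\rangle=-\langle H\tilde y/\Sigma,v'\rangle
 +O\big(L_0^\beta(\sqrt\delta X+\delta^{-1/2}J^{-\beta})\big). \]
We have $|\tilde y|/\Sigma\lesssim dM^\beta$. So
$|H\tilde y/\Sigma|_*\lesssim dL_0^\beta$ by \eqref{source}, and \eqref{pairs}
for the primed system gives
\[ \langle H\tilde y/\Sigma,v'\rangle=\langle H\tilde y/\Sigma,f'/\Sigma'\rangle+O(\sqrt\delta\,dL_0^\beta). \]
Since $L_0$ and $\psi$ are arbitrary, these three relations say that
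\[ \fn{y+\cI[\1_{M\le R}\,\tilde y/(\Sigma\Sigma')]}_\beta
 \lesssim\sqrt\delta\,(X+d)+\delta^{-1/2}J^{-\beta}. \]
By Lemma~\ref{lem:flow}.ii.\ the left hand side is $\gtrsim d$. With
\eqref{Xbound} and small $\delta$ we obtain $d\lesssim\delta^{-1/2}J^{-\beta}$.
The second part of \eqref{Xbound} completes the proof, as both resolvents fix the
constants.
\end{proof}

\subsection{Convergence of the processes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(N_j,\sigma_j)$ be as in i., with generators $\cL_j$ and processes $u^j$.

\emph{Resolvents.}
Let $f\in\cH_{\ge1}$ be supported in some set $\{M\le R_0\}$, and let
$v_j=(1-\cL_j)^{-1}f$. For each $J$, condition \eqref{close} holds for any two
sufficiently late members of the sequence. By Theorem~\ref{thm:stability},
$\1_{M\le L}v_j$ is Cauchy for each $L$. By Lemma~\ref{lem:tail} and
Corollary~\ref{cor:resolvent}.i.,
$\limsup_j\|\1_{M\ge L}v_j\|\to0$ as $L\to\infty$. So $v_j$ converges in $\cH$ to
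some $v$. By density, the contractions $(1-\cL_j)^{-1}$ converge strongly.
Interlacing two sequences shows that the limit depends only on $\sigma$.

Let $G\in\cH_{\ge1}$ have finitely many chaos components and support in
$\{M\le L\}$. By Lemma~\ref{lem:schur}.i.\ and \eqref{gain}, the part of
$\langle\cA G,v_j\rangle$ with $M_2>R$ is $O_{G}(R^{-\e/4}\|f\|)$, uniformly in
$j$. So the limit satisfies
\begin{equation}\label{limiteq}
 \langle(1+\cS+\cA)G,v\rangle=\langle G,f\rangle ,
\end{equation}
now with $c$ in place of $c_N$. Since $\tn{v}_0\lesssim\|f\|$, this extends to all
$f\in\cH_{\ge1}$. Hence the limiting resolvent is injective. Its adjoint is its
conjugate by $(-1)^n$, so it also has dense range.

We use the Trotter--Kato theorem \cite[Theorem III.4.9]{EN00}: if the resolvents
of a sequence of contraction semigroups converge strongly at one point to an
operator with dense range, then the semigroups converge strongly to a strongly
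continuous semigroup with that resolvent. The limit $(P_t)$ is Markovian and
preserves $\mu$. The finite-dimensional distributions of $u^j$ therefore converge
to those of the stationary Markov process with semigroup $(P_t)$.

\emph{Tightness.}
We use the resolvent argument of \cite{KV86}. For $F\in L^2(\mu)$, $\tau>0$ and
$v=(\tau^{-1}-\cL_j)^{-1}F$, the integral $\int_0^tF(u^j_s)\dd s$ is the sum of
$v(u^j_0)-v(u^j_t)+\tau^{-1}\int_0^tv(u^j_s)\dd s$ and a martingale with variance
$2t\|\cS_j^{1/2}v\|^2$. Thus
\begin{equation}\label{KV}
 \mathbb E\Big|\int_0^tF(u^j_s)\dd s\Big|^2\lesssim\tau\langle F,(\tau^{-1}-\cL_j)^{-1}F\rangle,\qquad t\le\tau .
\end{equation}
Let $\psi$ be the kernel of $u(\varphi)$, so that the nonlinear drift is
$F=\cA_+\psi$. For $t\le1$ we take $\tau=t$ and rescale by \eqref{scaling} with
$\lambda=t^{1/z}$. This gives a resolved pair on the plane or on a larger torus.
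It turns $t\cL_j$ into the new generator, and it multiplies $\|\psi\|_E^2$ by
$t^{2r/z}$. Corollary~\ref{cor:resolvent}.iii.\ with $R=0$ gives
\[ \mathbb E\Big|\int_0^tF(u^j_s)\dd s\Big|^2\lesssim t^{2r/z}\|\psi\|_E^2 . \]
As $2r>z$, Kolmogorov's criterion shows that the nonlinear drift is tight. The
linear drift and the Brownian part are tight because
$\sigma_j(\rho)\le\sigma_j(1)(\rho+\rho^{2r})$. So $u^j(\varphi)$ is tight in
$C(\mathbb{R}_+)$ for each $\varphi$. By Mitoma's theorem \cite{Mit83}, this
implies tightness of $u^j$ as a continuous distribution-valued process. This
proves i.

\emph{The equation.}
For $R\le N_j$, the drifts with cutoffs $N_j$ and $R$ differ by $\cA_+[h]\psi$
with $|h|\le\1_{M\ge R}$. By \eqref{KV} with $\tau=1$ and
Corollary~\ref{cor:resolvent}.iii., their time integrals differ by
$O_{t,\varphi}(R^{-\e/2})$ in $L^2$, uniformly in $j$. For fixed
$F\in L^2(\mu)$, the integrals $\int_0^tF(u^j_s)\dd s$ converge in law jointly
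with $u^j$. Indeed, all marginals equal $\mu$, so $F$ can be approximated by
bounded continuous cylinder functions. Letting $j\to\infty$ and then
$R\to\infty$ in \eqref{approx} proves ii.

For iii., choose for each $j$ a resolved pair whose resolvent is within $1/j$ of
that of $u^{\sigma_j}$, in a metric for the strong topology on contractions. We
can arrange that these pairs satisfy the assumptions of i. Then the resolvents of
$u^{\sigma_j}$, and hence their semigroups, converge to those of $u^\sigma$. The
tightness bounds are inherited by the processes $u^{\sigma_j}$.
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $f\ne0$ be a one-particle function with bounded support, and let
$v=\int_0^\infty e^{-t}P_tf\dd t$. Then $v\ne0$.

If $u^0$ were Gaussian, $P_t$ would preserve the first chaos, and $v$ would be a
one-particle function. Taking two-particle functions $G$ in \eqref{limiteq} would
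give $c(p,q)v(p+q)=0$ almost everywhere. This forces $v=0$, which proves i.

Now let $f$ be supported in $\{|k|\ge R\}$. By conservation of momentum, the
approximations $v_j$ are supported in $\{M\ge R\}$. Lemma~\ref{lem:tail} and
Corollary~\ref{cor:resolvent}.ii.\ give
$\|v_j\|^2\lesssim R^{-1/6}\langle f,v_j\rangle$. So
$0<\|v\|^2\le\frac12\langle f,v\rangle$ for large $R$. If $u^0_t$ were a function
of $u^0_0$ for some $t>0$, then $P_t$ would be an isometry. By contractivity and
the semigroup property, so would every $P_s$. Differentiating $\|P_sv\|^2$ at
$s=0$ would give $\|v\|^2=\langle f,v\rangle$. This contradiction proves ii.

The rescaling \eqref{scaling} maps $u^{N,\sigma}$ to
$u^{\lambda N,\lambda^z\sigma(\cdot/\lambda)}$ in law, and it preserves resolved
pairs. By Theorem~\ref{thm:main}.i., it maps $u^\sigma$ to
$u^{\lambda^z\sigma(\cdot/\lambda)}$. For $\sigma=0$ this is iii. In both cases
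of iv.\ we have $\lambda^z\sigma(\cdot/\lambda)=\lambda^{z-2\theta}\sigma\to0$.
The claims follow from parts iii.\ and i.\ of Theorem~\ref{thm:main}.
\end{proof}

\appendix
\section{Auxiliary results}

\begin{lemma}[The equation with cutoff]\label{lem:finiteN}
Let $(N,\sigma)$ be resolved. For $f\in\cH^N_{\ge i}$, equation
\eqref{resolvent} has a unique solution $v\in\cH^N_{\ge i}$. It satisfies
$\|(1+\cS)^{1/2}v\|^2=\langle f,v\rangle$ and $\tn{v}_0<\infty$. The equation
may be tested with any $G\in\cH^N_{\ge i}$ with $\|\cS^{1/2}G\|<\infty$, in the
sense that the boundary terms caused by truncating the chaos expansion vanish
along a subsequence. The closure of $\cL$ on cylinder functions generates a Markov
semigroup that preserves $\mu$.
\end{lemma}

We take $u^{N,\sigma}$ to be the stationary diffusion with this semigroup. On a
torus its modes below $N$ solve a finite-dimensional SDE.

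\begin{proof}
The modes above $N$ form an independent Ornstein--Uhlenbeck process, so we work
in $\cH^N$. There $E\le N^\e\cS$, and $\cS$ and $\cA$ are bounded on each chaos.
By \eqref{vertex} and the Cauchy--Schwarz inequality, the chaos components satisfy
\begin{equation}\label{graded}
 |\langle\cA_+G_n,v_{n+1}\rangle|\le C_Nn\|\cS^{1/2}G_n\|\,\|v_{n+1}\| .
\end{equation}
So the boundary terms are $n$ times a summable sequence, and they vanish along a
subsequence. The equation truncated to finitely many chaoses is solvable because
$\cA$ is antisymmetric. A weak limit gives a solution with
$\|\cS^{1/2}v\|<\infty$, and testing with $v$ gives the energy identity.

For uniqueness, let $v\in\cH^N_{\ge i}$ solve the equation with $f=0$, and put
$t_n=\sum_{l\le n}\|(1+\cS)^{1/2}v_l\|^2$. Testing with $\sum_{l\le n}v_l$ and
using \eqref{graded} gives $t_n^2\le C_N^2n^2\|v_{n+1}\|^2(t_n-t_{n-1})$. If
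$v\ne0$, then for large $n$
\[ \frac1{C_N^2n^2\|v_{n+1}\|^2}\le\frac1{t_{n-1}}-\frac1{t_n}. \]
So the left hand side is summable. Since $\|v_{n+1}\|^2$ is summable too, the
Cauchy--Schwarz inequality gives $\sum1/n<\infty$, which is false.

The same argument for $-\cA$ shows that $1-\cL$ maps the polynomial cylinder
functions onto a dense set. On smooth cylinder functions of polynomial growth,
$\cL$ is a diffusion operator with $\int\cL F\dd\mu=0$. It is therefore
dissipative, and $\langle\cL F,(F-1)_+\rangle\le0$. Its closure generates a
contraction semigroup by the Lumer--Phillips theorem. The last inequality
characterizes generators of sub-Markovian semigroups
\cite[Proposition I.4.3]{MR92}, and $\cL1=0$.
\end{proof}

\begin{lemma}[Stability of the one-loop flow]\label{lem:flow}
There is an absolute constant $d_0\in(0,\frac12]$ such that the following holds.
\begin{enumerate}[i.]
\item With $\Sigma^0=1+\cS+\tilde\gamma^0$ we have
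$\fn{\cI[1/\Sigma^0]-\gamma^0}_0\lesssim\delta$.
\item Let $\gamma$ and $\gamma'$ be any admissible families for resolved pairs
$(N,\sigma)$ and $(N',\sigma')$. Let $R\le N\wedge N'$, or let $R=\infty$ and
$N=N'$. Then, for $\beta\in\{0,\e/10\}$ and every $y$ with $\fn{y}_\beta<\infty$,
\[ \fn{y}_\beta\lesssim\fn{y+\cI[\1_{M\le R}\,\tilde y/(\Sigma\Sigma')]}_\beta . \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R'=N\wedge(R/2)$, with $R=\infty$ and $\beta=0$ in part i. In part ii.\ we
normalize $\fn{y}_\beta=1$. We integrate over $q=k-p$. On the support of
$\bar\Phi_L$ we have $|p|\simeq|q|>L\ge|k|$. So both integrands are
$\lesssim\e|k|^{2r}|q|^{\beta-z}$.

Call $q$ exceptional if $|q|\le K^2L$, or if $|q|$ is within a factor $4$ of a
point of $\LL\cup\{R'\}$. The exceptional $q$ contribute
\[ \lesssim(\e\log K+\e/\delta)|k|^{2r}L^{\beta-\e}\lesssim\delta|k|^{2r}L^{\beta-\e}. \]
For the other $q$, the cutoffs reduce to $\1_{|q|<R'}$, and $\ell$ is the smallest
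point $\ell(q)$ of $\LL$ with $\ell(q)\ge|q|$. For these $q$, the relations
\eqref{vertex}, \eqref{Phibar} and \eqref{ODEbounds} give
\[ \bar\Phi_Lc^2=\alpha^2|k|^{2r}\big(\sin^22(\arg k-\arg q)+O(\delta)\big),\qquad
 \Sigma=2|q|^{2r}b(|q|)\big(1+O(\delta+\fn{\gamma-\gamma^0}_0)\big), \]
and likewise for $\Sigma'$, with the function $\hat b$ that \eqref{ODE} assigns to
$(N',\sigma')$. The logarithmic derivatives of $b$ and $\hat b$ are $O(1/\rho)$.
So on a torus we may replace Riemann sums by integrals, with the same error.

Since $g^2\alpha^2/4=\e/\pi$, we get
\[ \cI[1/\Sigma^0]_L(k)=|k|^{2r}\frac\e\pi\int_{L<|q|<N}
 \frac{\sin^22(\arg k-\arg q)}{|q|^{2r}b(|q|)}\dd q+O(\delta|k|^{2r}L^{-\e}). \]
In polar coordinates the main term is $|k|^{2r}D(L)$. This proves i.

For ii., let $e$ be the sum of $\delta+d_0$ and the norm on the right hand side
of the claim. For $\rho\ge1$ define
\[ Y(\rho,\varphi)=\frac\e\pi\int_{\rho<|q|<R'}
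 \frac{\sin^22(\varphi-\arg q)\,y_{\ell(q)}(q)}{|q|^{4r}\,b(|q|)\,\hat b(|q|)}\dd q . \]
By the above and the symmetry in $p$ and $q$,
\begin{equation}\label{yY}
 |k|^{-2r}y_L(k)=-Y(L,\arg k)+O(eL^{\beta-\e}).
\end{equation}
The function $Y(\rho,\cdot)$ is a linear combination of $1$, $\cos4\varphi$ and
$\sin4\varphi$, of size $O(\rho^{\beta-\e})$. It changes by
$O(\delta\rho^{\beta-\e})$ when $\rho$ changes by a factor of at most $K$.
Inserting \eqref{yY} in the definition of $Y$ therefore gives, for $\rho\le R'$,
\[ Y(\rho,\cdot)+\e\int_\rho^{R'}\varpi(t)\,\mathcal QY(t,\cdot)\frac{\dd t}t=O(e\rho^{\beta-\e}),\qquad
 \varpi(t)=\frac{t^{-2\e}}{b(t)\hat b(t)}\in[0,1]. \]
Here $\mathcal Q$ is convolution with $\frac1\pi\sin^22\varphi$ on the circle.

On $\cos4\varphi$ and $\sin4\varphi$, the operator $\mathcal Q$ has eigenvalue
$-\frac12$. For the norm $\sup\rho^{\e-\beta}|\cdot|$, the integral operator then
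has norm at most $\e/(2\e-2\beta)\le\frac59$. So these components of $Y$ are
$O(e\rho^{\beta-\e})$. On constants the eigenvalue is $1$. If
$Y_0+\e\int_\rho^{R'}\varpi Y_0\dd t/t=h$, then
\[ Y_0(\rho)=h(\rho)-\e\int_\rho^{R'}\varpi(t)\exp\Big(-\e\int_\rho^t\varpi(t')\frac{\dd t'}{t'}\Big)h(t)\frac{\dd t}t , \]
so this component is $O(e\rho^{\beta-\e})$ as well. Now \eqref{yY} gives
$1\lesssim e$. The claim follows if $d_0$ and $\delta$ are small enough.
\end{proof}

On the plane, $M$ can be large because there are many particles with small
momentum. The last lemma shows that no mass escapes in this way.

\begin{lemma}[Tail bound]\label{lem:tail}
Let $R$ be larger than an absolute constant, let $\tau=R^{-1/2}$, and let
$\Psi=\exp\big(-\tau\sum_j(1+|k_j|)^{-2/3}\big)$. For $f\in\cH^N_{\ge1}$ and
$v=(1-\cL)^{-1}f$,
\[ \|\1_{M\ge R}v\|^2\lesssim|\langle v,(1-\Psi)f\rangle|+R^{-1/6}\tn{v}_0^2 . \]
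\end{lemma}

\begin{proof}
Testing the equation with $(1-\Psi)v$ gives
\[ \langle(1-\Psi)v,v\rangle\le\langle v,(1-\Psi)f\rangle+|\langle[\cA_+,\Psi]v,v\rangle| . \]
We have
$|\Psi(\zeta,k)-\Psi(\zeta,p,q)|\lesssim\tau\Psi(\zeta,k)\big(1\wedge(m\wedge|k|)^{-1}\big)^{2/3}$.
By Lemma~\ref{lem:schur}.i.\ with $\omega=1$, the commutator term is
$\lesssim|v|_1\|Z^{1/2}v\|$, where
\[ Z=\tau^2\Psi^2\big(M+(M\wedge n)M/w_1\big). \]
Let $a=n^{5/3}(n+M)^{-2/3}$. Jensen's inequality gives $\Psi\le e^{-\tau a}$, and
H\"older's inequality gives $E\ge M^{2r}n^{1-2r}$. For $M\le1$ we have
$Z\lesssim\tau^2$. For $M\ge1$ we treat $M\le n$ and $M\ge n$ separately and find
\[ \frac{Z}{Ew_1}\lesssim\tau^2e^{-2\tau a}(M\wedge n)\,n^{1+2\e}M^{\e-1}
 \lesssim\tau^2e^{-2\tau a}a^{4/3}\lesssim\tau^{2/3}. \]
So the commutator term is $\lesssim\tau^{1/3}|v|_1^2=R^{-1/6}|v|_1^2$. This
controls $v$ on $\{\Psi\le\frac12\}$.

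If $\Psi>\frac12$ and $M\ge R$, then $a\le M^{1/2}$, which forces
$n\lesssim M^{7/10}$. Hence $Ew_1\gtrsim M\ge R$ on this set, and it contributes
$\lesssim R^{-1}|v|_1^2$.
\end{proof}

\end{document}
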